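\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,latexsym}
\usepackage[margin=1.1in]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}

\newcommand{\bp}{\noindent{\sc Proof: }}
\newcommand{\ep}{\hfill $\Box$ \par\medskip}
\newcommand{\D}{\mathbb D}
\newcommand{\T}{\mathbb T}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cD}{\mathcal D}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}
\title{A Pick problem on the polydisk with no inner solution}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\setcounter{section}{-1}
\section{Introduction}

Given finitely many nodes $\lambda_i$ in the polydisk $\D^d$ and complex
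numbers $\omega_i$, the {\it Pick problem} asks for a function $\phi$ in the
closed unit ball of $H^\infty(\D^d)$ with $\phi(\lambda_i)=\omega_i$ for every
$i$. When $d=1$, Pick \cite{pick} proved that there is such a function exactly
when
\[
\left(\frac{1-\bar\omega_i\omega_j}{1-\bar\lambda_i\lambda_j}\right)\ \geq\ 0,
\]
and that it can then be chosen to be a finite Blaschke product. In particular it
can be chosen {\it inner}, that is, of modulus one almost everywhere on the
distinguished boundary $\T^d$.

On the bidisk, the criterion for solvability is due to Agler \cite{agler}, and
Agler and McCarthy \cite{am99} showed that a solvable problem again has a
rational inner solution. In \cite{am00} they began the study of what other
solutions look like, and found that a non-degenerate extremal problem with three
nodes has just one solution, which is inner. Kosi\'nski \cite{kos} solved the
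three point problem in every dimension, once more with inner functions; the
uniqueness sets of these problems are described in \cite{km}.

A solvable problem is {\it extremal} if all of its solutions have norm one. If it
is not extremal, an inner solution is easy to write down, whatever the dimension
and the number of nodes. There is then a polynomial solution $p$ of norm less
than one. If $B$ is a product of one-variable Blaschke factors that vanishes at
the nodes and is divisible by a high power of $z_1\cdots z_d$, then the function
with boundary values $(p+B)/(1+\bar pB)$ is an inner solution (compare
\cite[Thm 5.5.1]{rud69}).

For extremal problems with $d\geq3$ and more than three nodes the question has
been open. Amar and Thomas \cite{at} proved that the set on which a solution
approaches modulus one has a hull containing some of the nodes. Bharali and
Chandel \cite{bc} asked how close to inner a solution must be, and noted that the
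existence of an inner solution was unknown even for generic data. The
corresponding question for rational inner functions is posed in Knese's survey
\cite{knese}. Our main result is that finitely many interpolation conditions can
exclude every inner function, rational or not.

\begin{theorem}\label{main}
Let $d\geq9$. There are an extremal Pick problem on $\D^d$ and a number
$\delta>0$ such that every solution $\phi$ satisfies
\[
\int_{\T^d}|\phi|^2\ \leq\ 1-\delta^2 .
\]
Moreover $\|\phi-g\|_\infty\geq\delta$ for every solution $\phi$ and every
linear combination $g$ of inner functions.
\end{theorem}

We deduce this from a second theorem, which says that a finite Pick problem can
force all of its solutions to contain a copy of any function whose Taylor series
can be calculated. Call a complex number dyadic if its real and imaginary parts
are dyadic rationals. We say that $h=\sum h_nz^n$ is {\it computable} if some
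algorithm, given $n$ and $l$, returns a dyadic number within $4^{-l}$ of $h_n$.
We say that $h$ is {\it dyadic} if the $h_n$ are themselves dyadic and some
algorithm returns them exactly.

\begin{theorem}\label{univ}
Let $h\in H^\infty(\D^m)$ be computable and non-zero, and let $d=m+8$. There are
an extremal Pick problem on $\D^m\times\D^{d-m}$, a constant coefficient
differential operator $\cD$ in the last $d-m$ variables, and a number $c_0>0$,
such that every solution $\phi$ satisfies
\begin{equation}\label{copy}
(\cD\phi)(z,0)\ =\ c\,(z_1\cdots z_m)^6\,h(z)+P(z)
\end{equation}
for some constant $c$ with $|c|\geq c_0$ and some polynomial $P$ of degree at
most $12$ in each variable. If $h$ is dyadic and $m\geq2$, one can take $d=m+7$.
\end{theorem}

It was already known that the inner functions generate a proper closed
subalgebra of $H^\infty(\D^2)$; this is a theorem of Kon \cite{kon}. The
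obstruction we use, lower semi-continuity of means over circles, is familiar
from the theory of inner functions on the ball \cite{rud86}. The difficulty is
to impose such an obstruction with finitely many nodes. In Section~\ref{secnet}
we use six auxiliary variables to impose pointwise linear conditions on a torus,
some of which are in force on only a part of it. In Section~\ref{secsys} we turn
these into functional equations. Theorem~\ref{univ} is proved in
Section~\ref{secmach}, and Theorem~\ref{main} in Section~\ref{secex}.

We do not know whether Theorem~\ref{main} holds for $3\leq d\leq8$. Our problems
have extremal proper subproblems, so they also leave open the case of generic
data.

\section{Notation and Preliminaries}

A {\it Schur function} is an element of the closed unit ball of
$H^\infty(\D^d)$. We specify a solvable Pick problem by giving a Schur function
$\phi_*$ and a finite set $\Lambda\subset\D^d$; the solutions are the Schur
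functions that agree with $\phi_*$ on $\Lambda$. An extremal problem stays
extremal when $\Lambda$ is enlarged. Integrals over tori are with respect to
normalized Lebesgue measure, and $\N$ contains $0$.

We identify functions in $H^\infty(\D^k)$ with their boundary values. A non-zero
one is non-zero almost everywhere on $\T^k$ \cite[Thm 3.3.5]{rud69}. Put
\[
Z=z_1\cdots z_k,\qquad \cH_M=Z^{-M}H^\infty(\D^k),\qquad
\cP_M=\cH_M+\overline{\cH_M},
\]
where the bar denotes complex conjugation. The space $\cP_M$ contains the real
and imaginary parts of its elements, and its real elements are the real parts of
the elements of $\cH_M$. Multiplication by a trigonometric polynomial of degree
at most $a$ in each variable sends $\cH_M$ into $\cH_{M+a}$ and $\cP_M$ into
$\cP_{M+a}$. The Fourier spectrum of a function in $\cP_M$ lies in
\begin{equation}\label{spec}
\{\nu:\ \nu_i\geq-M\mbox{ for all }i\}\ \cup\ \{\nu:\ \nu_i\leq M\mbox{ for all }i\}.
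\end{equation}
We write
\[
K_N(\theta)\ =\ \frac1{N^2}\Big|\sum_{j=0}^{N-1}e^{ij\theta}\Big|^2
\ =\ \frac{\sin^2(N\theta/2)}{N^2\sin^2(\theta/2)}
\]
for the Fej\'er kernel, normalized to have maximum $1$. Its mean is $1/N$.

The first lemma is a special case of a theorem of Scheinker \cite{sch}.

\begin{lemma}\label{mono}
Let $g_*$ be a monomial on $\D^l$ with unimodular coefficient. There is a finite
subset of $\D^l$ on which no other Schur function agrees with $g_*$.
\end{lemma}

\bp
Let $g_*$ have degree $a$, and choose sets $A\subset\D$ and $B\subset\T$ with
$a+1$ elements each. Suppose a Schur function $g$ agrees with $g_*$ at all the
points $\zeta\omega$, where $\zeta\in A$ and $\omega\in B^l$. A Blaschke product
of degree $a$ is determined among Schur functions by $a+1$ values, so
$g(\zeta\omega)=\zeta^ag_*(\omega)$ for all $\zeta\in\D$. Hence the homogeneous
part of $g$ of degree $a$ agrees with $g_*$ on $B^l$, and so equals $g_*$. By
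Parseval's identity the other parts vanish.
\ep

Next we describe the obstruction. For $\phi\in H^\infty(\D^2\times\D^{d-2})$,
write $\phi(z,w)=\sum_n\phi_n(z,w)$, with $\phi_n$ homogeneous of degree $n$ in
$z$. For $z\in\T^2$ define
\[
\tau_\phi(z)\ =\ \limsup_{n\to\infty,\ \T^2\ni z'\to z}\ \|\phi_n(z',\cdot)\|_2 ,
\]
where the norm is that of $H^2(\D^{d-2})$. This is an upper semi-continuous
function of $z$, and for fixed $z$ it is a semi-norm in $\phi$.

\begin{lemma}\label{tau}
We have $\tau_\phi\leq\|\phi\|_\infty$ and
\[
\int_{\T^d}|\phi|^2+\int_{\T^2}\tau_\phi^2\ \leq\ \|\phi\|_\infty^2 .
\]
In particular, if $\phi$ is inner then $\tau_\phi=0$ almost everywhere.
\end{lemma}

\bp
For every $z'\in\T^2$, the function $(\zeta,w)\mapsto\phi(\zeta z',w)$ is
bounded by $\|\phi\|_\infty$. So for $n>n_0$,
\[
\sum_{j\leq n_0}\|\phi_j(z',\cdot)\|_2^2+\|\phi_n(z',\cdot)\|_2^2
\ \leq\ \|\phi\|_\infty^2 .
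\]
The finite sum is continuous in $z'$. Let $n\to\infty$ and $z'\to z$, then let
$n_0\to\infty$, and integrate over $z$.
\ep

Finally, we shall need to cut a bounded analytic function into pieces, each of
which vanishes on an open part of the torus. This is done with Vitushkin's
localization operator (see \cite{gam}).

\begin{lemma}\label{cut}
Every $h\in H^\infty(\D^l)$ can be written on $\T^l$ as
$h=\sum_{\omega\in\{\pm1\}^l}\psi_\omega$, where $\psi_\omega$ belongs to
$\cP_0$ and vanishes on a neighborhood of the point $\omega$.
\end{lemma}

\bp
Let $\Omega$ be the complement of $\T$ in the Riemann sphere. Choose
$\chi\in C_c^\infty(\C)$ equal to $0$ on a disk $U_1$ about $1$, and equal to
$1$ on a disk $U_{-1}$ about $-1$. For $g\in H^\infty(\Omega)$ put
\[
V_1g(z)=\chi(z)g(z)-\frac1\pi\int\frac{g(\zeta)\,\bar\partial\chi(\zeta)}{z-\zeta}\,dA(\zeta),
\qquad V_{-1}g=g-V_1g .
\]
These functions are bounded by a constant times $\|g\|_\infty$, and are
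annihilated by $\bar\partial$ on $\Omega$. On $U_{\pm1}$, the function
$V_{\pm1}g$ is a multiple of the integral, so it extends analytically to
$\Omega\cup U_{\pm1}$.

Extend $h$ by zero to the other components of $\Omega^l$, and apply
$V_{\omega_i}$ in the $i^{\rm th}$ variable for each $i$. Analytic dependence on
the other variables is preserved at each step. We obtain functions $g_\omega$,
bounded and analytic on $\prod_i(\Omega\cup U_{\omega_i})$, whose sum on
$\Omega^l$ is the extension of $h$. Let $\psi_\omega$ be the boundary value of
$g_\omega$ from $\D^l$ minus its boundary value from the exterior polydisk
$\{|z_i|>1\mbox{ for all }i\}$. The first is in $H^\infty$, the second is in
$\overline{H^\infty}$, and they agree near $\omega$.
\ep

\section{Pointwise constraints}\label{secnet}

A {\it network} on $\T^k$ consists of a linear subspace $L$ of $\R^{2r}$ and
real trigonometric polynomials $x_1,\dots,x_r$, of degree at most one in each
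variable, with $|x_j|<1$. Each index $j\leq r$ is labeled either a {\it product}
or a {\it switch}. For a product we require that $x_j>0$ everywhere.

A {\it flow} is a tuple $(\alpha,\beta)=(\alpha_1,\beta_1,\dots,\alpha_r,\beta_r)$
of real functions in $\cP_6$ that, for almost every $z\in\T^k$, takes its value
in $L$ and satisfies
\begin{equation}\label{flow}
\alpha_j(z)+x_j(z)\beta_j(z)=0\qquad\mbox{whenever }x_j(z)\geq0 .
\end{equation}
The flow is {\it strict} if, for every switch $j$, we have $\beta_j=0$,
$\alpha_j\in\cP_0$, and $\alpha_j=0$ on a neighborhood of $\{x_j\geq0\}$.

Throughout this section we fix a network and a strict flow $(\alpha,\beta)$. We
shall construct a Pick problem on $\D^{k+6}$ each of whose solutions gives rise
to a flow.

First we encode $L$ by real homogeneous forms in $u=(u_1,u_2)$. Call such a form
{\it split} if it is a non-zero multiple of a product of distinct factors
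$u_1-tu_2$ with $t>0$. Among forms of a given degree this is an open condition.
Put
\[
p_0=\prod_{i=1}^{2r}(u_1-iu_2),\qquad
q_j=\prod_{\substack{1\leq i\leq 2r+1\\ i\neq2j-1,\,2j}}(u_1-iu_2)
\qquad(1\leq j\leq r).
\]
By Lagrange interpolation, $p_0$ and the $2r$ forms $u_1q_j,\,u_2q_j$ are a
basis for the forms of degree $2r$. Let
\[
\widetilde L=\Big\{cp_0+\sum_{j=1}^r(b_ju_1+a_ju_2)q_j:\ c\in\R,\
(a_1,b_1,\dots,a_r,b_r)\in L\Big\}.
\]
This space contains the split form $p_0$, so it has a basis of split forms.
Define forms $p_1,\dots,p_{N-1}$ as follows:

\medskip
(a) for $1\leq j\leq r$, let $p_j=(u_1-x_j(z)u_2)\,q_j$;

(b) for $r<j\leq r'$, let the $p_j$ be a basis of $\widetilde L$ consisting of
split forms;

(c) for $r'<j<N$, let the $p_j$ be split forms that span the forms of degree
$2r+1$.
\medskip

\noindent
Thus $p_j$ is split for every $z$, unless $j$ is a switch.

Choose $\varepsilon>0$ with $\varepsilon p_j^2\leq\frac18$ on
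$\T^k\times[0,1]^2$ for all $j$. Introduce one more variable $s\in[0,1]$, and put
$y=1-\frac74s$ and $y_j=y-\varepsilon p_j^2$, so that $-\frac78\leq y_j\leq1$.
Let
\[
F_j=\begin{cases}
4y_j^3-3y_j&\mbox{if $j$ is a switch,}\\
1-\varepsilon p_j^2&\mbox{for all other }j<N,\\
-1&\mbox{if }j=N.
\end{cases}
\]
All of these take values in $[-1,1]$. Finally let $\theta_j=2\pi j/N$.

\begin{lemma}\label{model}
There are $\eta>0$ and a function $H_*(z,s,u,\theta)$ with the following
properties.

{\rm(i)} It is a polynomial in $(s,u)$, of degree at most $3$ in $s$, and a
trigonometric polynomial of degree at most $N-1$ in $\theta$, with coefficients
in $\cH_6$.

{\rm(ii)} $H_*(z,s,u,\theta_j)=F_j$ for $1\leq j\leq N$.

{\rm(iii)} For $j\leq r$, the part of $\re\partial_\theta H_*(z,0,u,\theta_j)$
of degree $2r$ in $u$ is $3\eta(\beta_ju_1+\alpha_ju_2)q_j$.

{\rm(iv)} For almost every $z\in\T^k$, we have $|H_*|\leq1$ on
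$[0,1]^3\times\R$.
\end{lemma}

\bp
Choose $A_j,B_j\in\cH_6$ with real parts $\alpha_j,\beta_j$, taking
$A_j\in\cH_0$ and $B_j=0$ when $j$ is a switch. Since the flow takes values in
$L$, there are $C_j\in\cH_6$ with
\begin{equation}\label{sum1}
\sum_{j\leq r}(\beta_ju_1+\alpha_ju_2)q_j\ =\sum_{r<j\leq r'}(\re C_j)\,p_j .
\end{equation}
The difference $y_j^2-y^2$ is divisible by $p_j^2$, has degree one in $s$, and
has degree at most $4$ in each $z_i$. So by (c) we can write
\begin{equation}\label{sum2}
\sum_{j\ {\rm a\ switch}}4(y_j^2-y^2)A_ju_2q_j\ =\sum_{r'<j<N}R_j\,p_j ,
\end{equation}
where the $R_j$ are polynomials in $(s,u)$, of degree at most one in $s$, with
coefficients in $\cH_6$. Define
\[
D_j=\begin{cases}
(4y^2-1)(B_ju_1+A_ju_2)q_j&\mbox{if $j$ is a product,}\\
(4y_j^2-1)A_ju_2q_j&\mbox{if $j$ is a switch,}\\
-(4y^2-1)C_jp_j&\mbox{if }r<j\leq r',\\
-R_jp_j&\mbox{if }r'<j<N,
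\end{cases}
\]
and $D_N=-\sum_{j<N}D_j$.

We claim that there is a constant $C$ such that, for almost every $z$, all
$(s,u)\in[0,1]^3$ and all $j$,
\begin{equation}\label{room}
|D_j|^2\leq C,\qquad(\re D_j)^2\leq C(1-|F_j|).
\end{equation}
The first inequality is clear. By (\ref{sum1}) and (\ref{sum2}), $\re D_N=0$. If
$j<N$ is not a switch, then $1-|F_j|=\varepsilon p_j^2$ and $\re D_j$ is a
bounded multiple of $p_j$; for products this uses (\ref{flow}). If $j$ is a
switch, strictness shows that $|\alpha_j|$ is at most a constant times
$\max(0,-x_j)$. As $u_1,u_2\geq0$, it follows that $|\alpha_ju_2q_j|$ is at most
a constant times $|p_j|$. On the other hand,
\[
2(1-|F_j|)\ \geq\ 1-F_j^2\ =\ (1-y_j^2)(4y_j^2-1)^2
\ \geq\ \tfrac18\,\varepsilon p_j^2\,(4y_j^2-1)^2 .
\]
This proves (\ref{room}).

Write $\kappa_j=K_N(\theta-\theta_j)$, choose $\eta>0$ with $16NC\eta^2\leq1$,
and put
\[
H_*\ =\ \sum_{j=1}^N\kappa_j\,\big[F_j+\eta\sin(\theta-\theta_j)D_j\big].
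\]
The coefficients of $e^{\pm iN\theta}$ in $\kappa_j\sin(\theta-\theta_j)$ do not
depend on $j$. As $\sum D_j=0$, these terms cancel, which gives (i). At
$\theta=\theta_j$ we have $H_*=F_j$ and $\partial_\theta H_*=\eta D_j$, which
gives (ii) and (iii).

For (iv), let $S=N^{-2}\sin^2(N\theta/2)$. Then
\[
\sum_j\kappa_j=1,\qquad\kappa_j\geq S,\qquad\kappa_j\sin^2(\theta-\theta_j)\leq4S .
\]
By (\ref{room}),
$|\eta\sin(\theta-\theta_j)\re D_j|\leq\frac12(1-|F_j|)+\frac12C\eta^2\sin^2(\theta-\theta_j)$.
Since $F_N=-1$ and $F_{N-1}\geq0$, we get, for either sign,
\[
1\pm\re H_*\ \geq\ \frac12\sum_j\kappa_j(1\pm F_j)-2NC\eta^2S
\ \geq\ \frac S2-\frac S8 .
\]
So $(\re H_*)^2\leq1-S/4$. By the Cauchy--Schwarz inequality,
$(\im H_*)^2\leq4NC\eta^2S\leq S/4$.
\ep

We now transfer $H_*$ to the polydisk. Let $n$ bound its degree in $u_1$ and in
$u_2$, and put $b=4n+1$. The function $J(t)=(2+t+t^{-1})/4$ maps $\T$ onto
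$[0,1]$, and we make the substitution
\[
s=J(t_1),\qquad u_1=J(t_2),\qquad u_2=J(t_3),\qquad e^{i\theta}=t_4 .
\]
Then $G_*=Z^6t_1^3t_2^nt_3^nt_4^{N-1}H_*$ is a polynomial in $t$ of multi-degree
at most $(6,2n,2n,2N-2)$, with coefficients in $H^\infty(\D^k)$. Hence
\[
\phi_*(z,w)\ =\ w_5^{6b+4n}\,w_6^{2N-2}\
G_*\Big(z,\frac{w_1}{w_5^b},\frac{w_2}{w_5},\frac{w_3}{w_5},\frac{w_4}{w_6}\Big)
\]
is a polynomial in $w$, and by Lemma~\ref{model}(iv) it is a Schur function on
$\D^k\times\D^6$.

In the other direction, let $\phi$ be any Schur function on $\D^k\times\D^6$.
Let $G_\phi(z,t)$ be the coefficient of $\zeta^{6b+4n}\xi^{2N-2}$ in
\[
\phi(z,\ \zeta^bt_1,\ \zeta t_2,\ \zeta t_3,\ \xi t_4,\ \zeta,\ \xi).
\]
Because $6b+4n<7b$, this is a polynomial in $t$ of multi-degree at most
$(6,7b,7b,2N-2)$. By Cauchy's estimate it is bounded by $1$ for $t\in\T^4$.
Divide it by $Z^6t_1^3t_2^nt_3^nt_4^{N-1}$, and average over the eight points
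$(t_1^{\pm1},t_2^{\pm1},t_3^{\pm1},t_4)$. The result is a function
$H_\phi(z,s,u,\theta)$ that has properties (i) and (iv) of Lemma~\ref{model},
and has degree at most $7b$ in each $u_i$. Each of its coefficients is of the
form $Z^{-6}(\cD\phi)(z,0)$, for a constant coefficient differential operator
$\cD$ in $w$ that does not depend on $\phi$. Notice that $H_{\phi_*}=H_*$.

\begin{lemma}\label{pin}
Let $\rho=(\rho_1,\rho_2,\rho_3):\T^k\to[0,1]^3$ be a triple of trigonometric
polynomials, and let $\theta\in\R$. Suppose that $H_*(z,\rho(z),\theta)$ is
identically $1$ or identically $-1$. Then there is a finite set
$\Lambda\subset\D^{k+6}$ such that every Schur function $\phi$ that agrees with
$\phi_*$ on $\Lambda$ has norm one and satisfies
$H_\phi(z,\rho(z),\theta)=H_*(z,\rho(z),\theta)$.
\end{lemma}

\bp
Choose $M$ so that each $Z^M\rho_a$ is a polynomial. For $z\in\overline\D^k$ and
$a=1,2,3$, let $v_a,v_a'$ be the roots of
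\[
v^2-(4\rho_a(z)-2)Z^Mv+Z^{2M}=0 .
\]
For $z\in\T^k$ the roots are unimodular. The power sums $v_a^l+(v_a')^l$ are
polynomials in $z$, so they are bounded by $2$ on $\overline\D^k$ for every $l$,
and therefore $|v_a|,|v_a'|\leq1$ there. Where $Z\neq0$, the number
$t_a=v_a/Z^M$ satisfies $t_a^{-1}=v_a'/Z^M$ and $J(t_a)=\rho_a(z)$.

For $(z,\zeta,\xi)\in\D^{k+2}$ define
\[
g_\phi=\frac18\sum(v_1')^3(v_2')^n(v_3')^n\,
\phi\big(z,\ \zeta^bZ^{M(b-1)}v_1,\ \zeta v_2,\ \zeta v_3,\ \xi e^{i\theta},\ \zeta Z^M,\ \xi\big),
\]
where the sum is over the eight ways of ordering the three pairs of roots. By
symmetry, each term of the Taylor series of $\phi$ contributes a polynomial. So
$g_\phi$ is analytic, and $\|g_\phi\|_\infty\leq\|\phi\|_\infty$. The
coefficient of $\zeta^{6b+4n}\xi^{2N-2}$ in $g_\phi$ is
\[
e^{i(N-1)\theta}\,Z^{6+M(3+6n+6b)}\,H_\phi(z,\rho(z),\theta).
\]
When $\phi=\phi_*$ there are no other terms, so $g_{\phi_*}$ is a monomial with
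unimodular coefficient. By Lemma~\ref{mono}, agreement at finitely many points
forces $g_\phi=g_{\phi_*}$. As each value of $g_\phi$ is determined by eight
values of $\phi$, the lemma follows.
\ep

Lemma~\ref{pin} gives information over the whole of $\T^k$ at once. To get a
condition on a part of $\T^k$, we shall use it to determine the cubic $F_j$ of a
switch completely. This cubic attains the value $1$ on an additional ray, which
meets the square $[0,1]^2$ away from the origin only when $x_j(z)\geq0$.

\begin{prop}\label{net}
There are an extremal Pick problem on $\D^k\times\D^6$, solved by $\phi_*$, and
a $2r$-tuple $\cD$ of constant coefficient differential operators in $w$, such
that
\[
\re\big(Z^{-6}(\cD\phi)(z,0)\big)
\]
is a flow for every solution $\phi$, and equals $3\eta(\alpha,\beta)$ when
$\phi=\phi_*$.
\end{prop}

\bp
Let $\Gamma\subset[0,1]^2$ be a product of two sets with $7b+1$ elements. We
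apply Lemma~\ref{pin} finitely many times, with $\theta=\theta_j$ and the
following choices of $\rho=(s,u)$, and take the union of the sets of nodes.

\begin{itemize}
\item If $j<N$ is not a switch: $s=0$ and $u=(ct,c)$, for each factor $u_1-tu_2$
of $p_j$ and for $14b+1$ small constants $c>0$. Here $t$ is a constant or
$x_j(z)$, and $F_j=1$.
\item If $j$ is a switch: $u\in\Gamma$ and
$s=\frac47(1\mp\frac12-\varepsilon p_j^2)$. Here $0<s<1$, $y_j=\pm\frac12$, and
$F_j=\mp1$.
\item If $j=N$: $s=0$ and $u\in\Gamma$. Here $F_N=-1$.
\end{itemize}
The resulting problem is extremal. Let $\phi$ be a solution, fix $z\in\T^k$
outside a suitable null set, and put $\Phi=\re H_\phi(z,\cdot)$. Then
$|\Phi|\leq1$ on $[0,1]^3\times\R$. Let
\[
E_j(u)=\partial_\theta\Phi(0,u,\theta_j),
\]
and let $e_j$ be the homogeneous part of $E_j$ of degree $2r$. The polynomial
$E_j$ vanishes at every $u\in[0,1]^2$ for which $\Phi(0,u,\theta_j)=\pm1$. No
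frequency of $\partial_\theta\Phi$ is a multiple of $N$, so
\begin{equation}\label{kirch}
\sum_{j=1}^Ne_j=0 .
\end{equation}

The polynomial $E_N$ vanishes on $\Gamma$, so $e_N=0$. Suppose $j<N$ is not a
switch. On each line where $p_j=0$, the polynomial $E_j$ has more zeros than its
degree. So it vanishes on these lines, and $p_j$ divides $e_j$. Thus $e_j=0$ for
$j>r'$, and $e_j\in\widetilde L$ for $r<j\leq r'$.

Suppose $j$ is a switch. For $u\in\Gamma$, the cubics $\Phi(\cdot,u,\theta_j)$
and $F_j(\cdot,u)$ are bounded by $1$ on $[0,1]$, and take the same values
$\pm1$ at two interior points. Both have zero derivative at these points, so
they coincide. By the degree bound in $u$, they coincide for all $u$. Now
$F_j(0,u)=1$ whenever $p_j(z,u)=0$. Therefore $E_j$, and with it $e_j$, vanishes
on the lines where $q_j=0$, and also on the line $u_1=x_j(z)u_2$ if
$x_j(z)\geq0$.

So for every $j\leq r$, product or switch, we can write
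$e_j=(\beta_j'u_1+\alpha_j'u_2)q_j$. As $x_j<1$, we have $q_j(x_j,1)\neq0$, and
hence $(\alpha',\beta')$ satisfies (\ref{flow}). By (\ref{kirch}),
$\sum_{j\leq r}e_j\in\widetilde L$, which means that $(\alpha',\beta')\in L$.

The numbers $\alpha_j',\beta_j'$ are fixed real linear combinations of the
coefficients of $e_j$. So, as functions of $z$, they have the form
$\re(Z^{-6}(\cD\phi)(z,0))$, and in particular lie in $\cP_6$. Their values for
$\phi_*$ are given by Lemma~\ref{model}(iii).
\ep

\section{Linear systems}\label{secsys}

Let $k\geq2$. A {\it linear system in $k$ variables} is a finite list of
conditions on finitely many unknown functions $g_1,g_2,\ldots\in H^\infty(\D^k)$,
each condition being of one of two kinds:

\medskip
(E) $\sum_jP_jg_j=0$, where the $P_j$ are given polynomials;

(I) $g_j$ does not depend on $z_i$, for a given pair $i,j$.
\medskip

\begin{prop}\label{sys}
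Suppose $(h_j)$ satisfies a linear system in $k$ variables. Then there are an
extremal Pick problem on $\D^k\times\D^6$, a solution $\phi_*$, and a constant
coefficient differential operator $\cD$ in the last six variables, with the
following property. To each solution $\phi$ there corresponds a tuple
$(g_j(\phi))$ satisfying the system, in such a way that:

{\rm(i)} $(g_j(\phi_*))$ is a positive multiple of $(h_j)$;

{\rm(ii)} each Taylor coefficient of $g_j(\phi)$ is a real-linear function of
finitely many Taylor coefficients of $\phi$;

{\rm(iii)} $(\cD\phi)(z,0)-Z^6g_1(\phi)(z)$ is a polynomial of degree at most
$12$ in each variable.
\end{prop}

\bp
Let us first see what a network can express. A real unknown in $\cP_6$ can be
stored as the coordinate $\beta_j$ of a product with $x_j=\frac12$, and a
complex unknown by its real and imaginary parts. The subspace $L$ imposes
arbitrary real-linear relations with constant coefficients. Products with
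$x_j=(2+\re z_i)/4$ and $x_j=(2+\im z_i)/4$ allow us to multiply a real unknown
by $\re z_i$ and $\im z_i$. Hence we can impose $\psi'=z_i^{\pm1}\psi$ on complex
unknowns, and all the coordinates involved in this lie in $\cP_6$ as long as
$\psi\in\cP_5$. Lastly, a switch with $\beta_j=0$ requires a real unknown to
vanish on $\{x_j\geq0\}$.

Take a complex unknown $\psi_j$ for each $g_j$. Choose $R\geq7$ so that all the
polynomials in the system have degree at most $R-7$. Build a network as follows.

\begin{enumerate}
\item For each condition (E), form the necessary monomial multiples of the
$\psi_j$, and require $\sum_jP_j\psi_j=0$.
\item For each $i$ and $j$, form $z_i^{-6}\big(\prod_{l\neq i}z_l^R\big)\psi_j$,
multiplying by the positive powers first.
\item For each condition (I), introduce new unknowns $\psi_\omega$, indexed by
$\omega=(\omega_l)_{l\neq i}\in\{\pm1\}^{k-1}$, with sum $\psi_j$. Form
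$z_i^6\psi_\omega$ and $z_i^{-6}\psi_\omega$. Require $\psi_\omega$ to vanish
where
\[
\frac1{2k}\Big(\epsilon-\sum_{l\neq i}(1-\omega_l\re z_l)\Big)\ \geq\ 0 .
\]
This set is $U_\omega\times\T$, where the last factor is the $z_i$ circle, and
$U_\omega$ is a closed neighborhood of $\omega$ that shrinks to $\omega$ as the
constant $\epsilon>0$ tends to $0$.
\end{enumerate}
Take $\psi_j=h_j$, and in step 3 take the $\psi_\omega$ given by
Lemma~\ref{cut}, regarding $h_j$ as a function of $k-1$ variables. Every
multiplication by $z_i^{\pm1}$ is then applied to an element of $\cP_5$. So for
small $\epsilon$ we have a strict flow, and we apply Proposition~\ref{net} to it.

Let $\phi$ solve the resulting Pick problem, and let $\psi_j,\psi_\omega$ now
denote the unknowns of its flow. Define $g_j(\phi)$ to be the orthogonal
projection of $\psi_j$ onto $H^2(\D^k)$. Properties (i) and (ii) are immediate.

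Suppose $\nu$ is in the spectrum of $\psi_j$ and $\nu_i<0$. The function formed
in step 2 belongs to $\cP_6$, so (\ref{spec}) gives $\nu_l\leq6-R<0$ for all
$l\neq i$. Repeating the argument with one such $l$ in place of $i$ gives
$\nu_i\leq6-R$. Thus
\begin{equation}\label{gap}
\mbox{the spectrum of $\psi_j-g_j(\phi)$ lies in }
\{\nu:\ \nu_l\leq6-R\mbox{ for all }l\}.
\end{equation}
It follows that $P_j\cdot(\psi_j-g_j(\phi))$ is orthogonal to $H^2$. By step 1,
the $g_j(\phi)$ satisfy the conditions (E).

By Proposition~\ref{net}, $\psi_j=A+\bar B$, where $A$ and $B$ both have the
form $Z^{-6}(\cD\phi)(z,0)$. Consider
\[
A-g_j(\phi)\ =\ (\psi_j-g_j(\phi))-\bar B .
\]
On the spectrum of the left-hand side every coordinate is at least $-6$. By
(\ref{gap}), on the spectrum of the right-hand side every coordinate is at most
$6$. This proves (iii), and shows that each $g_j(\phi)$ is bounded.

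It remains to check the conditions (I). Expand $z_i^6\psi_\omega\in\cP_6$ in a
Fourier series in $z_i$. By (\ref{spec}), for $n>6$ the coefficient of $z_i^n$
is a function in $H^\infty(\D^{k-1})$ divided by a monomial. It vanishes on
$U_\omega$, so it is zero. Therefore $\psi_\omega$ has no positive frequencies
in $z_i$. In the same way, $z_i^{-6}\psi_\omega\in\cP_6$ shows that it has no
negative ones. So $\psi_j=\sum\psi_\omega$ does not depend on $z_i$, and neither
does $g_j(\phi)$.
\ep

\section{Finding the system}\label{secmach}

To prove Theorem~\ref{univ}, we need a linear system that determines $h$ up to a
constant factor. The first step is to see that one spare variable $z_0$ allows
substitutions. With the index $i$ understood, write $g[\sigma]$ for the result
of replacing $z_i$ by $\sigma$ in $g$.

\begin{lemma}\label{subst}
Let $g,g'\in H^\infty(\D^m)$, and let $\sigma$ be a polynomial in one variable
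that maps $\overline\D$ into $\D$. Then $g'=g[\sigma(z_i)]$ if and only if there
are bounded analytic functions $\tilde g,Q,Q'$ of $(z_0,\dots,z_m)\in\D^{m+1}$,
with $\tilde g$ independent of $z_i$, such that
\[
g-\tilde g=(z_i-\sigma(z_0))\,Q,\qquad g'-\tilde g=(z_i-z_0)\,Q' .
\]
\end{lemma}

\bp
Putting $z_i=\sigma(z_0)$ in the first equation gives $\tilde g=g[\sigma(z_0)]$.
Putting $z_0=z_i$ in the second then gives $g'=g[\sigma(z_i)]$. For the
converse, define $\tilde g$ by this formula, so that $Q$ and $Q'$ are analytic.
The maximum principle in $z_i$ shows that $Q$ is bounded. The function $Q'$ is a
difference quotient of $g'$ in $z_i$, and $\partial g'/\partial z_i$ is bounded
by Cauchy's estimate.
\ep

The next lemma expresses a computation by equations between generating
functions. Ideas of this kind appear in the work of Denef and Lipshitz \cite{dl}
on power series solutions of differential equations, and of Berg and Meinardus
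\cite{bm} on the Collatz iteration.

\begin{lemma}\label{machine}
Let $h\in H^\infty(\D^m)$ be computable. There is a linear system in $m+2$
variables for which the possible values of $g_1$ are exactly the constant
multiples of $h$. If $h$ is dyadic and $m\geq2$, then $m+1$ variables suffice.
\end{lemma}

\bp
Suppose first that $h$ is dyadic and $m\geq2$. Dividing by a power of $2$, we
can assume that $|\re h_n|+|\im h_n|\leq1$ for all $n$.

Consider a machine with registers $n=(n_1,\dots,n_m)\in\N^m$ and finitely many
states. Each state $q$ carries one instruction of the following kinds, in which
$b\geq2$ and $0\leq a<b$.
\begin{enumerate}
\item Replace $n_i$ by $bn_i+a$, and go to $q'$.
\item Replace $n_i$ by its quotient on division by $b$, and go to $q_a$, where
$a$ is the remainder.
\item Go to $q'$ if $n_i=0$, and to $q''$ otherwise.
\item Go to $q'$ or $q''$, each with probability $\frac12$.
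\item Halt, with output $o_q\in\{0,\pm1,\pm\sqrt{-1}\}$.
\end{enumerate}
Such a machine can simulate any Turing machine in the standard way
\cite{minsky}. The digits of $n_1$ and $n_2$ in a suitable base $b$ hold the two
halves of the tape, and instructions 1 and 2 move the head. The initial contents
of the registers can be made the input, as follows. Append a marker digit to
$n_2$, and move the binary digits of $n_1$ on top of it until $n_1=0$. Move them
back to $n_1$ as tape symbols until the marker has been removed. Then move the
binary digits of $n_2,\dots,n_m$ to $n_1$ as tape symbols, with separators.

So there is a machine, with initial state $q_*$, that does the following. It
computes integers with $h_n=(a+a'\sqrt{-1})/2^p$, and tosses $p$ coins. For
$|a|$ of the outcomes it returns ${\rm sgn}\,a$, for $|a'|$ others it returns
$\sqrt{-1}\,{\rm sgn}\,a'$, and for the rest it returns $0$. Started at
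$(q_*,n)$, it has a finite computation tree and expected output $h_n$.

Take an unknown power series $G_q$ for each state, and an unknown constant $c$.
According to the kind of instruction at $q$, impose the equation
\begin{equation}\label{eqs}
\begin{array}{ll}
1.&G_{q'}=z_i^aG_q[z_i^b]+\sum_{a'\neq a}z_i^{a'}E_{q,a'}[z_i^b],\\[3pt]
2.&G_q=\sum_{a}z_i^aG_{q_a}[z_i^b],\\[3pt]
3.&G_q=G_{q'}[0]+G_{q''}-G_{q''}[0],\\[3pt]
4.&2G_q=G_{q'}+G_{q''},\\[3pt]
5.&(1-z_1)\cdots(1-z_m)\,G_q=o_q\,c .
\end{array}
\end{equation}
Here the sums are over digits in base $b$, and the $E_{q,a'}$ are further
unknowns. Write $G_q=\sum W_q(n)z^n$. The equations say that $W_q(n)=o_qc$ at a
halting state, and that otherwise $W_q(n)$ is the average of $W$ over the
successors of $(q,n)$. By induction up the computation tree, they imply
$G_{q_*}=ch$. They also have a solution with $c=1$ and all coefficients bounded
by $1$: let $W_q(n)$ be the expected output starting from $(q,n)$, counting a
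run that does not halt as $0$.

Now use $G_q(z/2)$ and $E_{q,a'}(z/2)$ as the unknown functions. For the
solution just described, they belong to $H^\infty(\D^m)$. The substitutions in
(\ref{eqs}) become $\sigma(z_i)=2^{1-b}z_i^b$ and $\sigma(z_i)=0$. Add an
unknown $g_1\in H^\infty(\D^m)$ and the equation
\begin{equation}\label{last}
g_1(z/2)=G_{q_*}(z/2),
\end{equation}
whose left-hand side is obtained from $g_1$ by $m$ substitutions
$\sigma(z_i)=z_i/2$. We require all these unknowns to be independent of $z_0$,
and $c$ to be independent of every variable. By Lemma~\ref{subst} we have a
linear system in $m+1$ variables. It implies $g_1=ch$, and it can be satisfied
with $g_1=h$.

For a general computable $h$, let $a_{n,l}$ be the dyadic approximations to
$h_n$, and put $a_{n,-1}=0$. The series
\[
G(z,t)=\sum_{n,l}4^l(a_{n,l}-a_{n,l-1})\,z^nt^l
\]
in $m+1$ variables is dyadic, has bounded coefficients, and satisfies
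$G(z,\frac14)=h(z)$. The construction of (\ref{eqs}) used only that the
coefficients were bounded, so we can apply it to $G$. In place of (\ref{last}),
require that $g_1$ be independent of $t$ and that
$g_1(z/2)=G_{q_*}(z/2,\frac14)$. The right-hand side is obtained from the
unknown $G_{q_*}(z/2,t/2)$ by the substitution $\sigma(t)=\frac12$.
\ep

\noindent{\sc Proof of Theorem~\ref{univ}: }
Apply Proposition~\ref{sys} to the system of Lemma~\ref{machine}, and to a tuple
that satisfies it with first entry $h$. This gives an extremal problem on
$\D^d$. For each solution $\phi$ we have $g_1(\phi)=c(\phi)h$. By parts (i) and
(ii) of the proposition, $c(\phi_*)>0$, and $c(\phi)$ is continuous under
locally uniform convergence. Let $c_0=c(\phi_*)/2$.

Choose a dense sequence $\mu_1,\mu_2,\dots$ in $\D^d$. We claim that for some
$I$, every solution that also agrees with $\phi_*$ at $\mu_1,\dots,\mu_I$ has
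$|c(\phi)|\geq c_0$. Otherwise, Montel's theorem would give a sequence of
solutions with $|c|<c_0$ converging locally uniformly to $\phi_*$, contrary to
the continuity of $c$. Add these $I$ nodes to the problem.

Finally, in Proposition~\ref{sys}(iii), extract the coefficient of the sixth
power of each of the one or two variables of the system other than
$z_1,\dots,z_m$. This gives (\ref{copy}).
\ep

\section{Finding $h$}\label{secex}

It remains to find a dyadic function on the bidisk whose presence in $\phi$ is
detected by $\tau_\phi$. Its homogeneous terms will have narrow peaks that
accumulate on a set of positive measure.

\medskip
\refstepcounter{equation}\label{ex}
\noindent{\bf Example \theequation}\quad
Start with $d_0=0$ and $P_0=1$, and for $n\geq1$ define
\[
m_n=nd_{n-1}+1,\qquad d_n=d_{n-1}+2^{n+1}m_n,
\]
\[
b_n(\theta)=K_{2^{n+1}}(m_n\theta)\,P_{n-1}(\theta),\qquad P_n=P_{n-1}-b_n .
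\]
Both $b_n$ and $P_n$ are trigonometric polynomials of degree at most $d_n$, with
dyadic coefficients and values in $[0,1]$. The $P_n$ decrease to a function
$P_\infty\geq0$, and
\begin{equation}\label{half}
\sum_nb_n=1-P_\infty,\qquad\int_\T P_\infty\ \geq\ 1-\sum_{n\geq1}2^{-n-1}\ =\ \frac12 .
\end{equation}
Writing $e^{i\theta}=z_1/z_2$, put
\[
h(z_1,z_2)\ =\ \sum_{n\geq1}(z_1z_2)^{d_n}\,b_n(\theta).
\]
The $n^{\rm th}$ term is a homogeneous polynomial of degree $2d_n$, and these
degrees are strictly increasing. By (\ref{half}) the partial sums are bounded by
$1$ on $\T^2$. So $h$ is a dyadic Schur function.

Given $\theta$, choose a multiple $\vartheta_n$ of $2\pi/m_n$ with
$|\vartheta_n-\theta|\leq\pi/m_n$. Then $\vartheta_n\to\theta$. Bernstein's
inequality gives $|P_{n-1}'|\leq d_{n-1}$, so
\begin{equation}\label{peak}
b_n(\vartheta_n)\ =\ P_{n-1}(\vartheta_n)\ \geq\ P_\infty(\theta)-\frac\pi n .
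\end{equation}

\medskip
\noindent{\sc Proof of Theorem~\ref{main}: }
Apply Theorem~\ref{univ} to the function $h$ of Example~\ref{ex}. This gives an
extremal problem on $\D^9$. If $d>9$, place the nodes in $\D^9\times\{0\}$. The
problem is still solvable and extremal, and (\ref{copy}) still holds for every
solution, by restriction to $\D^9\times\{0\}$.

Let $C$ be the norm of the functional $f\mapsto(\cD f)(0)$ on $H^2(\D^{d-2})$,
and let $\phi$ be a solution. For large $n$, comparing the terms of degree
$2d_n+12$ in (\ref{copy}) gives
\[
c_0\,b_n(\theta)\ \leq\ C\,\|\phi_{2d_n+12}(z,\cdot)\|_2
\qquad\mbox{for all }z\in\T^2,\quad e^{i\theta}=z_1/z_2 .
\]
By (\ref{peak}), it follows that $\tau_\phi(z)\geq c_0P_\infty(\theta)/C$. So,
by (\ref{half}),
\[
\int_{\T^2}\tau_\phi\ \geq\ \delta:=\frac{c_0}{2C}.
\]
Lemma~\ref{tau} and the Cauchy--Schwarz inequality now give
$\int_{\T^d}|\phi|^2\leq1-\delta^2$.

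If $g$ is a linear combination of inner functions, then $\tau_g=0$ almost
everywhere, again by Lemma~\ref{tau}. Hence
$\tau_\phi\leq\tau_{\phi-g}\leq\|\phi-g\|_\infty$ almost everywhere, and
integrating gives $\|\phi-g\|_\infty\geq\delta$.
\ep

\end{document}
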